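\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\CO}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\Y}{\mathcal Y}
\newcommand{\CP}{\mathcal P}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ol}{\overline}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\et}{\mathrm{et}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Alb}{Alb}
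\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Zero-cycles over small fields]{Normal functions, Noether--Lefschetz curves, and zero-cycles over small fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By differentiating $p$-adic normal functions, we bound the multiplicities with which the Noether--Lefschetz curves of a two-parameter family in characteristic $p$ meet a suitable fixed curve. Our main application is the Mumford--Bloch theorem without extension of the ground field: over any algebraically closed field of transcendence degree at least two over $\F_p$, a smooth projective surface with $\rho<b_2$ has Albanese kernel of infinite rank. The bound on the transcendence degree is optimal. We obtain the same conclusion for abelian varieties, and show that a $K3$ surface of Picard number less than $22$ over such a field has points on no rational curve.
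\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S1}

This paper concerns the zero-cycles that a surface has over the field on which it is given, when that field is algebraically closed of characteristic $p>0$ but possibly small. We first study the curves along which the Picard number jumps in a two-parameter family, in the interior of the base (\S\ref{S2}) and then at its boundary (\S\ref{S3}). In the second half we construct multisections that stay irreducible over all of these curves at once (\S\ref{S4}), and detect their classes by an $\ell$-adic normal function (\S\ref{S5}). We close (\S\ref{S6}) with the fields for which the result fails. The rest of this introduction states the results and relates them to earlier work.

Let $X$ be a smooth projective connected variety over an algebraically closed field $k$ of characteristic $p$, and fix a prime $\ell\ne p$. Write $A_0(X)\subset\CH_0(X)$ for the classes of degree zero, and put
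\[
T(X):=\ker\big(A_0(X)\to\Alb(X)(k)\big),\qquad
H^2_{\tr}(X):=\frac{H^2(X,\Q_\ell(1))}{\NS(X)\otimes\Q_\ell}.
\]
Thus $H^2_{\tr}(X)$ has dimension $b_2(X)-\rho(X)$. Our main result is as follows.

\begin{thm}\label{T1}
Suppose that $k$ has transcendence degree at least $2$ over $\F_p$. If $X/k$ is a smooth projective connected surface with $\rho(X)<b_2(X)$, then $T(X)_\Q$ is infinite-dimensional.
\end{thm}

There is no hypothesis on $p$, on the Newton polygon of $X$, or on its field of definition. The statement is false for every $k$ of transcendence degree $0$ or $1$ (Proposition \ref{P61}). Theorem \ref{T1} is the case $\Gamma=\Delta_X$ of the following.

\begin{thm}\label{T2}
Let $k$ be as in Theorem \ref{T1}. Let $X$ and $Y$ be smooth projective connected varieties over $k$ with $\dim Y=2$, and let $\Gamma\in\CH^2(X\times Y)_\Q$. If
\[
\Gamma^*:H^2_{\tr}(Y)\to H^2_{\tr}(X)
\]
is nonzero, then $\Gamma_*\big(T(X)_\Q\big)\subset\CH_0(Y)_\Q$ is infinite-dimensional.
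\end{thm}

From this we deduce:

\begin{cor}\label{C1}
Let $k$ be as in Theorem \ref{T1}.
\begin{enumerate}
\item If $A/k$ is an abelian variety with $\rho(A)<b_2(A)$, then $T(A)_\Q$ is infinite-dimensional.
\item If $X/k$ is a $K3$ surface with $\rho(X)<22$, then the points of $X(k)$ that lie on no rational curve are Zariski dense.
\end{enumerate}
\end{cor}

These statements are proved in \S\ref{S5}. The prototype is Mumford's theorem over $\mathbb C$ \cite{Mu}, which Bloch extended to universal domains of any characteristic \cite[Appendix to Lecture 1]{Bl}. Bloch uses the generic point of the surface, and so needs two parameters that are transcendental \emph{over a field of definition of the surface}. Extending examples of Bloch, Nori and Schoen, Green, Griffiths and Paranjape \cite{GGP} showed that one such parameter suffices for a surface with $p_g>0$ over a number field. See \cite{GG} for higher dimensions, and \cite{Kah} for the Albanese kernel of a constant surface over the function field of a curve. In each case the cycle moves while the surface stays fixed. These methods do not apply when the moduli of $X$ already exhaust $k$, as for a product of elliptic curves with independent invariants $j_1,j_2$ over $k=\ol{\F_p(j_1,j_2)}$.

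To see the difficulty, spread the surface out to a smooth projective family $f:\Y\to U$ over a smooth surface $U$. Call an irreducible closed curve $D\subset U$ a \emph{Noether--Lefschetz curve} if the geometric generic fiber over $D$ has larger Picard number than the geometric generic fiber over $U$. A multisection with a nonzero cohomological invariant can still be trivial on the generic fiber, because it may be equivalent to a sum of divisors in the fibers over such curves. There are often infinitely many of these curves, so they cannot be removed from $U$. We control them as follows.

\begin{thm}\label{T3}
Let $\kappa$ be an algebraically closed field of characteristic $p$, let $F$ be the function field of a surface over $\kappa$, and let $Y/F$ be smooth, projective and geometrically connected. After replacing $F$ by a finite extension, one can find
\begin{itemize}
\item a smooth affine surface $U$ with function field $F$, and a smooth projective model $f:\Y\to U$ of $Y$,
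\item a function $\theta\in\CO(U)$ whose zero scheme is a nonempty smooth curve, and
\item an integer $N$,
\end{itemize}
such that on the normalization of every Noether--Lefschetz curve, $\theta$ has a zero of order at most $N$.
\end{thm}

In particular, for a prime $n>N$, every Noether--Lefschetz curve has irreducible preimage in the cover $y^n=\theta$. The proof rests on a simple device. A branch of a Noether--Lefschetz curve lies in the zero locus of a normal function with values in a formal group. Where this normal function vanishes, one of finitely many fixed algebraic functions becomes a $p$-th power. Its derivative then vanishes too, and this bounds the order of contact.

The local study of jumping loci by crystalline methods goes back to Maulik and Poonen \cite{MP}. In characteristic $p$, Ambrosi \cite{Am} and Christensen \cite{Ch} used Morrow's variational Tate theorem \cite{Mo}, as we do, to find fibers where the Picard number does not jump. Christensen also bounds the $p$-torsion in the cokernel of specialization over a dense open set; Lemma \ref{L31} is an estimate of that kind at the boundary. The inseparable obstruction of \S\ref{S22} is of the sort observed by D'Addezio \cite[\S6]{DA}, and differentiating it is in the spirit of Voloch's $p$-descent \cite{Vo}. In \S\ref{S5} we start from Bloch's class of the generic point, restrict it to a family of curves as in \cite{GGP}, and specialize by Serre's form of Hilbert irreducibility \cite{Se}.

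\section{Noether--Lefschetz curves I}\label{S2}

In this section and the next, $\kappa$, $F$ and $Y$ are as in Theorem \ref{T3}. We put $W=W(\kappa)$ and $K_0=W[1/p]$, with $|p|=1/p$.

\subsection{The $F$-isocrystal and its $p$-divisible group}\label{S21}

Choose a smooth projective model $f:\Y\to U$ over a smooth connected surface. Let $(\E,\nabla,\varphi)$ be the convergent $F$-isocrystal of second crystalline cohomology of the fibers. We shall pull it back to smooth connected $\kappa$-varieties and to the spectra of
\[
\kappa[[z,t]],\qquad \kappa[[z,t]][1/z],\qquad \kappa((u)).
\]
The letter $V$ denotes a $U$-scheme of one of these kinds. All of them are regular and locally have a finite $p$-basis. A \emph{Tate section} over $V$ is a section $c$ of $\E_V$ with $\nabla c=0$ and $\varphi c=pc$. The first Chern class of a line bundle on $\Y_V$ gives one. We use the following known results.

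\begin{enumerate}
\item[(A)] $\E$ is overconvergent (\cite{Am}; see also \cite{EV}). Hence, by semistable reduction \cite{Ke3}, after an alteration $U$ is the complement of a strict normal crossings divisor $Z_0$ in a smooth projective surface $\ol U$, and $\E$ extends to a locally free logarithmic $F$-isocrystal on $(\ol U,Z_0)$ with nilpotent residues.
\item[(B)] On a smooth curve, restriction from logarithmic $F$-isocrystals with nilpotent residues to convergent $F$-isocrystals on the complement of the logarithmic points is fully faithful (\cite[Theorem 1.1]{Ke1} and \cite[Theorem 6.4.5]{Ke2}).
\item[(C)] Over a smooth $\kappa$-variety, every Dieudonn\'e crystal comes from a $p$-divisible group \cite{dJ}. Over each $V$, the contravariant Dieudonn\'e functor $\mathbb D$ is fully faithful \cite[\S4.1]{BM}.
\item[(D)] Let $y\in U(\kappa)$ and let $\mathcal L_y$ be a line bundle on $\Y_y$. If $c_1(\mathcal L_y)$ extends to a Tate section over $\Spec\widehat\CO_{U,y}$, then a positive power of $\mathcal L_y$ extends to the family over $\widehat\CO_{U,y}$. This is the power series form of Morrow's theorem \cite[\S3]{Mo}.
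\end{enumerate}

We make the alteration in (A), which is the only extension of $F$ that we need. Shrink $U$ so that the Newton polygon of $\E$ is constant. The slope filtration \cite[Corollary 4.2]{Ke4} then gives a subobject $\E_{\le1}\subset\E$ with slopes in $[0,1]$, whose quotient has slopes $>1$. Every Tate section lies in $\E_{\le 1}$, as one checks at a geometric generic point of $V$.

\begin{lemma}\label{L21}
After shrinking $U$, there is a free Dieudonn\'e crystal $M$ on $U$ with $M[1/p]=\E_{\le1}$.
\end{lemma}

\begin{proof}
This is the lattice argument of \cite[\S2.6]{Ka1}. Take $U$ affine, with a $p$-complete smooth lift $A$ and a Frobenius lift $\sigma$. Let $E$ be the $A[1/p]$-module of $\E_{\le1}$, and let $C$ be the completion of $A_{(p)}$. Choose a crystal representing $\E_{\le 1}$. It spans a $\nabla$-stable $C$-lattice $M_0\subset E\otimes_A C$. For a lattice $M'$ write $\varphi[M']:=\varphi(\sigma^*M')$, and set
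\[
M_1:=\sum_{j\ge0}\varphi^j[M_0],\qquad M_2:=\bigcap_{j\ge0}p^{-j}\varphi^j[M_1].
\]
By the Dieudonn\'e--Manin theorem, $M_1$ is a lattice because the slopes are $\ge0$, and $M_2$ is a lattice because they are $\le1$. So the sum and the intersection are both finite. As $\sigma$ is flat, we get $pM_2\subset\varphi[M_2]\subset M_2$, and $M_2$ is $\nabla$-stable. After shrinking $U$, the finite $A$-module $M:=E\cap M_2$ is free and has the same properties. Its connection is topologically quasi-nilpotent, since $M$ is commensurable with the crystal first chosen.
\end{proof}

Shrinking once more, we take $U=\ol U\setminus Z$, where $Z$ is a reduced curve containing $Z_0$ and the support of a hyperplane section $H$. Then $U$ is affine, and it stays fixed from now on.

By (C), $M=\mathbb D(\G^\vee)$ for a $p$-divisible group $\G$ over $U$, and
\begin{equation}\label{E21}
\{\text{Tate sections over }V\}=\Hom_V(\Q_p/\Z_p,\G)\otimes\Q.
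\end{equation}
The Newton polygon being constant, there is an exact sequence
\[
0\to\G^0\to\G\to\G^{\et}\to0
\]
with $\G^{\et}$ \'etale and $\G^0$ a formal Lie group, each $\G^0[p^j]$ being finite and radicial over $U$ \cite[II.4.9]{Me}.

\subsection{Generic Tate sections}\label{S22}

Choose a tower of connected finite \'etale Galois covers $U_j\to U$ trivializing $\G^{\et}[p^j]$, and put
\[
\Lambda:=\varprojlim_j\G^{\et}[p^j](U_j).
\]
This is a finite free $\Z_p$-module. For $\lambda=(\lambda_j)\in\Lambda$, let $\CP_j(\lambda)\subset\G[p^j]_{U_j}$ be the fiber over $\lambda_j$. It depends only on $\lambda$ modulo $p^j$. It is finite, flat and radicial over $U_j$, so it has at most one point over any reduced $U_j$-scheme.

The scheme $\CP_j(\lambda)_{\rm red}$ is integral, and its function field is purely inseparable over $\kappa(U_j)$. Since $U_j$ is normal, the following are equivalent: this extension is trivial; $\CP_j(\lambda)\to U_j$ has a section; $\CP_j(\lambda)$ has a point over some separable extension of $\kappa(U_j)$. In that case we say that $\CP_j(\lambda)$ \emph{splits}. Multiplication by $p$ shows that $\CP_j(\lambda)$ splits whenever $\CP_{j+1}(\lambda)$ does. Set
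\[
\Lambda_0:=\{\lambda\in\Lambda\mid \CP_j(\lambda)\text{ splits for all }j\}.
\]
This is a closed subgroup, stable under the deck group of the tower. It is also saturated. Indeed, let $x_j$ be the sections attached to $p\lambda\in\Lambda_0$. Uniqueness gives $px_{j+1}=x_j$ and $x_1=0$. So $x_{j+1}$ is killed by $p^j$ and lifts $\lambda_j$, whence $\lambda\in\Lambda_0$.

By \eqref{E21}, a Tate section over $V$ determines an element of $\Lambda\otimes\Q$ up to the deck group. We call the section \emph{generic} if this element lies in $\Lambda_0\otimes\Q$. As $V$ is connected, this can be tested at any geometric point.

Now let $D$ be a Noether--Lefschetz curve. There are a smooth connected curve $D'$, finite and surjective over $D$, and a line bundle $\mathcal L$ on $\Y_{D'}$ whose class on the geometric generic fiber does not come from $\NS(Y_{\ol F})_\Q$. We fix such a pair, and write $c_D$ for the Tate section $c_1(\mathcal L)$ over $D'$.

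\begin{lemma}\label{L22}
\begin{enumerate}
\item If $V\to U$ is dominant and the function field of $V$ is separable over $F$, then every Tate section over $V$ is generic.
\item The section $c_D$ is not generic.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{E21} and the criterion for splitting.

For (2), suppose that a nonzero integer multiple of $c_D$ determines $\lambda\in\Lambda_0$. Take a closed point $y'\in D'$ with image $y\in U$. The sections of the $\CP_j(\lambda)$ give a homomorphism $\Q_p/\Z_p\to\G$ over $\widehat\CO_{U,y}$. At $y$ it agrees with the one given by the multiple of $c_D$, since both lift $\lambda$ over a field. By (D), the class of $\mathcal L_{y'}$ comes from $\NS(Y_{\ol F})_\Q$. But specialization of rational N\'eron--Severi groups from the geometric generic point of $D'$ to $y'$ is injective \cite[Proposition 3.6]{MP}. This contradicts the choice of $\mathcal L$.
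\end{proof}

\subsection{The normal function and its derivative}

Let $y\in U(\kappa)$, choose a lift of $y$ to the tower, and write $\widehat\CO=\widehat\CO_{U,y}$. The extension class of $\G$ is a $\Z_p$-linear map
\[
q:\Lambda\to\G^0(\widehat\CO):=\varprojlim_i\G^0(\widehat\CO/\mathfrak m^i),
\]
defined as in Serre--Tate theory \cite{Ka2}. Over an Artinian quotient $\CO'$ of $\widehat\CO$, take $j$ so large that $p^j$ kills $\G^0(\CO')$, lift $\lambda_j$ to $\tilde\lambda_j\in\G(\CO')$, and put $q(\lambda)=p^j\tilde\lambda_j$. From the definition,
\begin{equation}\label{E22}
q(\lambda)=0\text{ over }\CO'\iff\text{every }\CP_j(\lambda)\text{ has a point over }\CO'.
\end{equation}
In particular $q(\Lambda_0)=0$. The $q(\lambda)$ are the normal functions referred to in the introduction.

\begin{prop}\label{P23}
There are a connected finite \'etale cover $U'\to U$, a finite set $\mathcal W$ of nonzero $1$-forms on $U'$, and an integer $m\ge1$ with the following property. Let $R\subset U$ be a smooth closed curve. Suppose that the pullback of each $\omega\in\mathcal W$ to $R\times_UU'$ vanishes to order at most $m'$ at every point. Then every branch of every Noether--Lefschetz curve meets $R$ with multiplicity at most $m(m'+1)$.
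\end{prop}

\begin{proof}
Write $\Lambda=\Lambda_0\oplus\Lambda_1$ and $\Sigma=\Lambda_1\setminus p\Lambda_1$. The sets
\[
\{\lambda\in\Sigma\mid\CP_j(\lambda)\text{ does not split}\}
\]
are open, increase with $j$, and cover the compact set $\Sigma$. Fix $j$ for which this set is all of $\Sigma$, and put $U'=U_j$.

Only finitely many schemes $\CP=\CP_j(\lambda)$ with $\lambda\in\Sigma$ occur. For each, the function field of $\CP_{\rm red}$ contains an element $g\notin\kappa(U')$ with $g^p\in\kappa(U')$. After multiplying by a nonzero function on $U'$, we may assume that $g$ is regular on $\CP_{\rm red}$. Then $a:=g^p$ lies in $\CO(U')$ and is not a $p$-th power in $\kappa(U')$, so $da\ne0$. Lifting $g$ to $\CO(\CP)$, we get
\begin{equation}\label{E23}
(g^p-a)^m=0\quad\text{in }\CO(\CP),
\end{equation}
with one $m$ for all $\CP$. Let $\mathcal W$ consist of the forms $da$.

Consider a branch of a Noether--Lefschetz curve $D$ at a point $y\in R$, with equation $\delta\in\widehat\CO$. A point of $D'$ above this branch gives a map $\widehat\CO\to\kappa[[u]]$ with kernel $(\delta)$. By Lemma \ref{L22}, a multiple of $c_D$ determines an element $\lambda\in\Lambda\setminus\Lambda_0$. By \eqref{E22}, $q(\lambda)$ vanishes in $\G^0(\kappa[[u]])$. Write $\lambda=\lambda'+p^r\lambda''$ with $\lambda'\in\Lambda_0$ and $\lambda''\in\Sigma$. The group $\G^0(\kappa[[u]])$ has no $p$-torsion, because $\G^0[p]$ is radicial over $U$. Hence $q(\lambda'')$ vanishes there too. Its coordinates in the formal group are therefore divisible by $\delta$.

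Write $\widehat\CO_{R,y}=\kappa[[t]]$, and suppose that $\delta|_R$ is divisible by $t^i$. Then $q(\lambda'')$ vanishes over $\kappa[t]/(t^i)$, so $\CP_j(\lambda'')$ has a point over this ring. Evaluating \eqref{E23} there gives a series $g(t)$ with
\[
\ord_t\big(g(t)^p-a|_R\big)\ge i/m.
\]
Now differentiate. The $p$-th power disappears, leaving $\ord_t(da|_R)\ge i/m-1$. Thus $i\le m(m'+1)$.
\end{proof}

\section{Noether--Lefschetz curves II}\label{S3}

Proposition \ref{P23} says nothing about a Noether--Lefschetz curve that meets $R$ only at infinity. To rule this out we study branches at the boundary.

\subsection{Formal horizontal sections}

Let $x$ be a smooth point of $Z$, with local coordinates $z,t$ on $\ol U$ such that $Z=\{z=0\}$. Put $\fS=W[[z,t]]$, with Frobenius lift $z\mapsto z^p$, $t\mapsto t^p$. By (A), $\E$ gives a finite projective $\fS[1/p]$-module $\M$ with a Frobenius $\varphi$ and an integrable connection. The connection has at worst a logarithmic pole along $z=0$.

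Embed $\M$ as a direct summand of $\fS[1/p]^r$. For a vector of power series over $K_0$, let $\|\cdot\|\in[0,\infty]$ be the supremum of the absolute values of its coefficients. Let $\M(0)\subset K_0^r$ be the fiber at $z=t=0$, with its nilpotent residue $\Res$, and put
\[
L:=\{v\in\M(0)\mid \Res v=0,\ \varphi v=pv\}.
\]
This is a finite-dimensional $\Q_p$-vector space. Over $K_0[[z,t]]$ the connection is isomorphic to $d+\Res\,dz/z$. So each $v\in L$ is the value of a unique formal horizontal section
\[
\mu_v\in\M\otimes K_0[[z,t]].
\]
It is linear in $v$, and $\varphi\mu_v=p\mu_v$ by uniqueness. Let $L_0\subset L$ be the subspace on which $\|\mu_v\|<\infty$, that is, on which $\mu_v\in\M$.

By an \emph{arc} we mean a local $\kappa$-homomorphism $\kappa[[z,t]]\to\kappa[[u]]$ with $e:=\ord_uz$ finite and $\ord_ut\ge e$. Its \emph{direction} is $\tau=(t/z)(0)\in\kappa$. For each arc we choose a lift
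\[
\iota:\fS\to W[[u]],\qquad \iota(z)\in u^eW[[u]]^\times,\quad\iota(t)\in u^eW[[u]],
\]
and we put
\[
L(\iota):=\{v\in L\mid\|\iota^*\mu_v\|<\infty\}\supset L_0.
\]

A formal horizontal section of $\iota^*\M$ is determined by its value at $u=0$, which lies in $\ker\Res$. The Frobenius of $\iota^*\M$ for the lift $u\mapsto u^p$ is obtained from $\varphi$ by the logarithmic Taylor formula. At $u=0$ that formula is a polynomial in $\Res$ with constant term $1$, so the two Frobenius maps agree on $\ker\Res$. It follows that
\begin{equation}\label{E31}
\{c\in\iota^*\M\mid\nabla c=0,\ \varphi c=pc\}=\{\iota^*\mu_v\mid v\in L(\iota)\}.
\end{equation}

\begin{lemma}\label{L31}
There are a finite set $\Delta\subset\kappa$ and a constant $C>0$ such that
\[
\|\iota^*\mu_v\|\le C\|v\|
\]
for every arc with direction outside $\Delta$ and every $v\in L(\iota)$.
\end{lemma}

\begin{proof}
We first fix constants that do not depend on the arc. Let $\widehat\fS$ be the $p$-adic completion of $\fS[1/z]$, and let $\widehat M$ be the value of the crystal $M$ on it. Then $\widehat M[1/p]$ is a direct summand of $\widehat\fS[1/p]^r$. A basis of $M$ gives coordinate functions on $\widehat M$, which we extend to linear forms $l_i$ on $\widehat\fS[1/p]^r$. Choose $a\ge0$ such that $\widehat M\subset p^{-a}\widehat\fS^r$ and the $l_i$ have coefficients in $p^{-a}\widehat\fS$. Then choose $d_1\ge0$ and linear forms $l_i'$ with coefficients in $p^{-a}\fS$ such that
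\begin{equation}\label{E32}
z^{d_1}l_i\equiv l_i'\pmod{p^{a+1}\widehat\fS}.
\end{equation}

Let $(v_{ij})$ be the matrix of the Verschiebung on $M/pM$, with entries in $\CO(U)$. The equations
\begin{equation}\label{E33}
X_i^p=\sum_jv_{ij}X_j
\end{equation}
define a finite $\CO(U)$-algebra. So there is a monic $Q\in\CO(U)[X]$ that kills every $X_i$. Outside a finite set $\Delta$ of directions, each nonzero coefficient $g$ of $Q$ satisfies $\ord_ug=e\cdot\ord_xg$ along the arc, where $\ord_x$ is the order at the point $x$. The Newton polygon of $Q$ then gives an integer $d_2\ge0$ such that, along these arcs, every nonzero root of $Q$ has order at most $d_2e$. Put $d=d_1+d_2$.

Now take such an arc, and let $c=\iota^*\mu_v$ with $0\ne v\in L(\iota)$. It restricts to a Tate section over $\kappa((u))$. Scale $v$ by a power of $p$ so that $c$ lies in $\iota^*\widehat M$ but not in $p\,\iota^*\widehat M$. Then $\|c\|\le p^a$.

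Since $\varphi c=pc$, the Verschiebung sends $c$ to $\sigma^*c$. So the coordinates of $c$ modulo $p$ form a nonzero solution of \eqref{E33}. For some $i$, the reduction of $\iota(z)^{d_1}l_i(c)$ therefore has order at most $de$. By \eqref{E32}, the power series $l_i'(c)$ has a unit coefficient in degree at most $de$. Hence $c$ has a coefficient of absolute value at least $p^{-a}$ in degree at most $de$.

On the other hand, the coefficients of $c$ in these degrees are $W$-linear combinations of the coefficients of $\mu_v$ of total degree at most $d$. Those are bounded by $C_1\|v\|$, with $C_1$ independent of $v$ and of the arc. Thus $p^{-a}\le C_1\|v\|$, and $\|c\|\le p^{2a}C_1\|v\|$.
\end{proof}

\subsection{Tangent directions}

\begin{prop}\label{P32}
Let $x$ be a smooth point of $Z$. The branches at $x$ of the closures of all Noether--Lefschetz curves have only finitely many tangent directions.
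\end{prop}

\begin{proof}
Consider a branch of $\ol D$ at $x$ that is not tangent to $Z$. A point above it on the smooth completion of $D'$ gives an arc with the same direction. By (B), $c_D$ extends to a section of $\iota^*\M$. By \eqref{E31}, it equals $\iota^*\mu_v$ for some $v\in L(\iota)$.

Suppose that $v\in L_0$. Then $\mu_v$ is a Tate section over $\kappa[[z,t]][1/z]$. The fraction field of this ring is separable over $F$ by excellence, so $\mu_v$ is generic by Lemma \ref{L22}(1). It agrees with $c_D$ over $\kappa((u))$, which contradicts Lemma \ref{L22}(2). Hence $L(\iota)\ne L_0$.

Write $L=L_0\oplus L_1$, and suppose that the proposition is false. Then there are arcs $\iota_i$ with distinct directions $\tau_i\notin\Delta$, and vectors $v_i\in L(\iota_i)\cap L_1$ of norm $1$. Passing to a subsequence, we may assume that $v_i\to v\in L_1$ with $\|v\|=1$. Thus $\|\mu_v\|=\infty$.

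Let $d$ be the least degree in which the homogeneous part $\mu_v^{(d)}$ has norm greater than the constant $C$ of Lemma \ref{L31}. For large $i$, the coefficients of $\mu_{v_i}-\mu_v$ in degrees $\le d$ have absolute value at most $C$. Let $a_i,b_i\in W$ be the coefficients of $u^{e_i}$ in $\iota_i(z)$ and $\iota_i(t)$. The coefficient of $u^{de_i}$ in $\iota_i^*\mu_{v_i}$ is then
\[
\mu_v^{(d)}(a_i,b_i)+(\text{a vector of norm}\le C).
\]
Here $a_i$ is a unit and $b_i/a_i$ reduces to $\tau_i$. A nonzero binary form over $\kappa$ vanishes in only finitely many directions. So for almost all $i$ the first term has norm $\|\mu_v^{(d)}\|>C$. This contradicts Lemma \ref{L31}.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

Choose $a$ so that $aH-Z$ is very ample. Let $s_0$ be a section of $\CO(aH)$ whose divisor meets $Z$ transversally, at smooth points $x_1,\dots,x_b$ of $Z$. Let $\zeta$ be the canonical section of $\CO(Z)$. For $g\in H^0(\ol U,\CO(aH-Z))$, the curve
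\[
\ol R:=\{s_0+\zeta g=0\}
\]
meets $Z$ transversally at the same points. Put $R=\ol R\cap U$. We claim that for general $g$:
\begin{enumerate}
\item[(i)] the tangent line of $\ol R$ at each $x_i$ is not among the directions of Proposition \ref{P32};
\item[(ii)] $R$ is smooth;
\item[(iii)] each $\omega\in\mathcal W$ has only finitely many zeros on $R\times_UU'$.
\end{enumerate}

For (i), the tangent line at $x_i$ depends injectively on $g(x_i)$, and $aH-Z$ has no base points. The span of $s_0$ and the $\zeta g$ embeds $U$ in some $\PP^h$, with $R$ as a general hyperplane section, so (ii) is Bertini's theorem. For (iii), the pairs consisting of a point of $U'$ and a hyperplane through its image form an irreducible variety of dimension $h+1$. Since $\omega\ne0$ and $U'\to\PP^h$ is unramified, the wedge of $\omega$ with the differential of the equation of the hyperplane vanishes on a proper closed subset. That subset has finite fiber over a general hyperplane.

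Fix such a $g$, and let $D$ be a Noether--Lefschetz curve. Its closure meets $Z$, so by (i) it is not a component of $\ol R$. Again by (i),
\[
\sum_i(\ol D\cdot\ol R)_{x_i}=\sum_i\operatorname{mult}_{x_i}\ol D\le\ol D\cdot Z<\ol D\cdot\ol R,
\]
the last inequality because $aH-Z$ is ample. Hence $D$ meets $R$. By (ii), (iii) and Proposition \ref{P23}, each branch of $D$ meets $R$ with multiplicity bounded by some $N$ independent of $D$. Take for $\theta$ the quotient of $s_0+\zeta g$ by the canonical section of $\CO(aH)$. \qed

\section{Intermezzo: a normal form for multisections}\label{S4}

Keep $\kappa,F,U,\theta,N$ as in Theorem \ref{T3}. Let $X/F$ be smooth, projective and geometrically connected, of dimension $d\ge1$, with a rational point. There is no reason for $X$ to acquire new points over $F(\theta^{1/n})$. We construct instead a rational family of points of degree $n$ whose fields ramify along $\theta=0$ in the same way.

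\subsection{An Eisenstein equation}

\begin{lemma}\label{L41}
For every sufficiently large prime $n$, one can write $F(X)=F(x_1,\dots,x_d,w)$, where the $x_i$ are algebraically independent and $w$ has minimal polynomial
\begin{equation}\label{E41}
w^n+x_1\big(b_1w^{n-1}+\dots+b_n\big),\qquad b_i\in F[x_1,\dots,x_d],\quad b_n(0)=1.
\end{equation}
\end{lemma}

\begin{proof}
Take regular parameters $t_1,\dots,t_d$ at the rational point, and put $x_i=t_i/t_1$ for $i\ge2$. The order valuation at that point is trivial on $E=F(x_2,\dots,x_d)$ and has residue field $E$. It is thus a place of degree one of the one-variable function field $F(X)/E$. By Riemann--Roch, for large $n$ there is a function $x_1$ whose divisor of zeros is $n$ times this place.

The extension $F(X)/E(x_1)$ has degree $n$ and is totally ramified at $x_1=0$. A uniformizer $w$ generates it and satisfies an Eisenstein polynomial over $F[x_1,\dots,x_d]_{(x_1)}$. Multiply $w$ by a polynomial prime to $x_1$ to clear denominators. Then translate $x_2,\dots,x_d$ so that $b_n(0)\ne0$, and rescale $x_1$.
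\end{proof}

\subsection{The family}\label{S42}

Fix such a prime $n>\max(N,p,\ell)$. Choose $0\ne h\in\CO(U)$ such that all $hb_i$ have coefficients in $\CO(U)$. Since $d\theta\ne0$, we can also choose $\xi\in\CO(U)$ with $d\theta\wedge d\xi\ne0$. Introduce new variables $s=(s_1,\dots,s_d)$ and $y$ by
\[
x_1=\theta h^n(1+\theta\xi s_1),\qquad x_j=\theta hs_j\ \ (j\ge2),\qquad w=hy.
\]
After division by $h^n$, the polynomial \eqref{E41} becomes
\begin{equation}\label{E42}
\Phi(y;s)=y^n+\theta(1+\theta\xi s_1)\big(a_1y^{n-1}+\dots+a_n\big),\qquad a_i:=h^{n-i}b_i(x).
\end{equation}
By the choice of $h$, all the $a_i$ lie in $\CO(U)[s]$, and $a_n\equiv1\pmod\theta$.

Put $K=\kappa(\theta)$ and $\mathfrak o=\kappa[\theta]_{(\theta)}$. Let $B$ be the smooth locus of the generic fiber of $\theta:U\to\A^1$. It is a smooth affine curve over $K$ with function field $F$. Each closed point $b\in B$ is the generic point of a curve in $U$. We call $b$ a \emph{Noether--Lefschetz point} if this is a Noether--Lefschetz curve.

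\begin{lemma}\label{L42}
For every $c\in\mathfrak o^d$, the polynomial $\Phi(y;c)$ is irreducible over $F$, and over the residue field $K(b)$ of every Noether--Lefschetz point.
\end{lemma}

\begin{proof}
By Theorem \ref{T3}, each of these fields has a discrete valuation with value group $\Z$ that is nonnegative on $\CO(U)$ and gives $\theta$ a value $i\in[1,N]$. It is then nonnegative on $\mathfrak o$. The Newton polygon of $\Phi(y;c)$ is a single segment, so all roots have valuation $i/n$. As $n$ is a prime greater than $i$, each root generates an extension of degree $n$.
\end{proof}

The equation $\Phi=0$ defines a separable cover of $B\times_K\A^d_K$ with function field $F(X)$. Choose a dense affine open set $\Omega\subset B\times_K\A_K^d$ over which this cover
\[
\pi:\B\to\Omega
\]
is finite \'etale, and such that $X^0:=\B\times_B\Spec F$ is identified with an open subset of $X$. Let $g:\Omega\to S$ be the projection onto its open image $S\subset\A^d_K$. Its fibers are smooth affine curves. We are free to shrink $S$, replacing $\Omega$ and $\B$ by the preimages.

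\section{Proof of Theorem \ref{T2}}\label{S5}

\subsection{Reductions}

It suffices to show that $\Gamma_*\big(A_0(X)_\Q\big)$ is infinite-dimensional whenever $\Gamma^*\ne0$ on $H^2_{\tr}(Y)$. To see this, take a smooth complete intersection curve $C\subset X$. The map $J(C)\to\Alb(X)$ is surjective, so some homomorphism $\Alb(X)\to J(C)$ composes with it to multiplication by an integer $m\ge1$. The morphism $X\to\Alb(X)\to J(C)$ is given by a divisor on $X\times C$. Let $\Pi$ be its image in $\CH(X\times X)$. Then $m\Delta_X-\Pi$ maps $A_0(X)$ into $T(X)$. On $H^2(X)$ the map $\Pi^*$ factors through $H^2(C)$, so it is zero on $H^2_{\tr}(X)$. We may therefore apply the weaker statement to $\Gamma\circ(m\Delta_X-\Pi)$.

Extension of the ground field is injective on rational Chow groups and does not change $H^2_{\tr}$. So we may assume that $k$ has finite transcendence degree, still at least $2$. Choose an algebraically closed subfield $\kappa$ over which $k$ has transcendence degree exactly $2$.

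Suppose, for a contradiction, that $\Gamma_*\big(\CH_0(X)_\Q\big)$ is finite-dimensional. Then $k=\ol F$ for a finitely generated extension $F/\kappa$ over which all of the following are defined: $X$, $Y$, $\Gamma$, a point of $X$, generators of $\NS(Y)$, and a basis of $\Gamma_*\big(\CH_0(X)_\Q\big)$. Regarding $X$ and $Y$ as $F$-varieties from now on, we have
\begin{equation}\label{E51}
\Gamma_*\big(\CH_0(X_{\ol F})_\Q\big)\subset\CH_0(Y)_\Q.
\end{equation}
This persists under finite extension of $F$. We may thus apply Theorem \ref{T3} to $Y$, and then the construction of \S\ref{S4} to $X$. In doing so we also require $n>b_2(Y)+1$.

\subsection{The $\ell$-adic normal function}

Cohomology will be continuous \'etale cohomology \cite{Ja}. On $B$, and by pullback on any $B$-scheme, consider the lisse sheaf
\[
\TT:=R^2f_*\Q_\ell(2)\big/\big(\NS(Y)\otimes\Q_\ell(1)\big).
\]
By Deligne's decomposition theorem \cite{De1}, there is a morphism $Rf_*\Q_\ell(2)\to\TT[-2]$ that induces the projection in degree $2$. Fix one. For each smooth $K$-variety $V$ over $B$ it gives a regulator
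\[
r:\CH^2(\Y_V)_\Q\to H^4(\Y_V,\Q_\ell(2))\to H^2(V,\TT),
\]
compatible with pullback in $V$. Extend $\Gamma|_{X^0\times Y}$ to a class $\CZ\in\CH^2(\Y_\B)_\Q$. On $\Omega$ we have
\[
\pi_*\pi^*\TT=\TT\oplus\TT',
\]
where $\TT'$ is the kernel of the trace. Let $\alpha\in H^2(\Omega,\TT')$ be the second component of $r(\CZ)$.

\begin{lemma}\label{L51}
The class $\alpha$ is nonzero, however $S$ is shrunk.
\end{lemma}

\begin{proof}
If $\alpha=0$, then $n\,r(\CZ)=\pi^*\pi_*r(\CZ)$. Pull this identity back along $\Spec\ol F\to B$. The fiber of $\TT$ is dual, up to twist, to $\NS(Y)^\perp\subset H^2(Y_{\ol F})$, and $r(\CZ)$ becomes the map
\[
\NS(Y)^\perp\to H^2(X^0_{\ol F}),\qquad\beta\mapsto(\Gamma^*\beta)|_{X^0}.
\]
By purity, the kernel of $H^2(X_{\ol F})\to H^2(X^0_{\ol F})$ is spanned by divisor classes. So this map is nonzero, by the hypothesis on $\Gamma$.

The closure of the graph of $\pi:X^0\to\A^d_F$ is a correspondence from $X$ to $\PP^d_F$. It shows that $\pi_*\big((\Gamma^*\beta)|_{X^0}\big)$ is the restriction of a class in $H^2(\PP^d_{\ol F})$. Such classes vanish on $\A^d$. Hence $\pi_*r(\CZ)$ pulls back to zero, a contradiction.
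\end{proof}

By generic base change \cite[Th.~finitude, 1.9]{De2}, we may shrink $S$ so that the sheaves $R^ig_*\TT'$ are lisse and commute with base change.

\begin{lemma}\label{L52}
We have $R^ig_*\TT'=0$ for $i\ne1$.
\end{lemma}

\begin{proof}
The fibers of $g$ are affine curves, so only $i=0$ needs an argument. Let $\bar s$ be a geometric generic point of $S$. The function $\xi$ has nonzero differential on $B/K$, and $s_1$ is transcendental over $K$. So every component of $B_{\bar s}$ contains a simple zero of $1+\theta\xi s_1$.

Such a point lies over the generic point of the divisor $\{1+\theta\xi s_1=0\}\subset B\times\A^d$. There $a_n=b_n(0,x_2,\dots,x_d)\ne0$, so \eqref{E42} is an Eisenstein polynomial. The inertia group at this point acts transitively on the $n$ sheets of $\pi$, and trivially on $\TT$. It therefore has no invariants in $\TT'$.
\end{proof}

Put $\HH=R^1g_*\TT'$. By Lemmas \ref{L51} and \ref{L52}, $\alpha$ is a nonzero normal function
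\[
\nu\in H^1(S,\HH)=H^2(\Omega,\TT').
\]
For $c\in S(K)$, its value $\nu(c)\in H^1(K,\HH_c)=H^2(\Omega_c,\TT')$ is the restriction of $\alpha$ to the curve $\Omega_c=g^{-1}(c)$.

\begin{lemma}\label{L53}
There is a point $c\in\mathfrak o^d\cap S(K)$ with $\nu(c)\ne0$.
\end{lemma}

\begin{proof}
The class $\nu$ is a nonsplit extension of $\Q_\ell$ by $\HH$, as representations of $\pi_1(S)$. The image of $\pi_1(S)$ in this representation is a compact $\ell$-adic Lie group, so its Frattini subgroup is open. Consequently, for $c$ outside a thin subset of $S(K)$, the absolute Galois group of $K$ has the same image \cite[\S10.6]{Se}. For these $c$ we have $\nu(c)\ne0$. Here thin sets are defined using proper closed subsets and separable covers.

The field $K=\kappa(\theta)$ is Hilbertian \cite[Theorem 13.4.2]{FJ}, so $(K^\times)^d$ is not thin. It is covered by the images of $(\mathfrak o\setminus\{0\})^d$ under the $2^d$ maps $(s_j)\mapsto(s_j^{\pm1})$. Hence $\mathfrak o^d$ is not thin either.
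\end{proof}

\subsection{Vertical cycles}

We now obtain the contradiction by showing that \eqref{E51} forces $\nu(c)=0$ for every $c\in\mathfrak o^d\cap S(K)$.

By Lemma \ref{L42}, the smooth curve $\B_c=\pi^{-1}(\Omega_c)$ is integral. Its generic point is a point $P_c\in X(F_c)$ with $[F_c:F]=n$. The restriction $\CZ_c$ of $\CZ$ to $\Y_{\B_c}$ has generic fiber $\Gamma_*P_c$. By \eqref{E51}, this class comes from $\CH_0(Y)_\Q$. The localization sequence therefore gives
\begin{equation}\label{E52}
\CZ_c=\pi^*\CZ'+\sum_{b'}E_{b'},
\end{equation}
where $\CZ'\in\CH^2(\Y_{\Omega_c})_\Q$, the sum is over finitely many closed points $b'\in\B_c$, and $E_{b'}$ is a divisor with rational coefficients in the fiber over $b'$.

The class $r(E_{b'})$ is the image, under the Gysin map
\[
H^0(b',\TT(-1))\to H^2(\B_c,\TT),
\]
of the divisor class $[E_{b'}]$ taken modulo $\NS(Y)$. Put $b=\pi(b')$. If $b$ is not a Noether--Lefschetz point, then $[E_{b'}]=0$.

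Suppose that $b$ is a Noether--Lefschetz point. By Lemma \ref{L42}, $b'$ is the only point over $b$, and $[K(b'):K(b)]=n$. The absolute Galois group of $K(b)$ acts on $\NS(\Y_{\bar b})_\Q$ through a finite group. The order of this group is prime to $n$, since an automorphism of prime order $n$ of a rational vector space needs dimension at least $n-1>b_2(Y)$. The Galois group of $K(b')$ has index $n$, so it has the same image. Hence $[E_{b'}]$ lies in $H^0(b,\TT(-1))$. As $\pi$ is \'etale and $\pi^{-1}(b)=b'$, the class $r(E_{b'})$ is the pullback of the corresponding Gysin class at $b$.

Thus every term on the right of \eqref{E52} has regulator in $\pi^*H^2(\Omega_c,\TT)$. The $\TT'$-component $\nu(c)$ of $r(\CZ_c)$ is therefore zero. This contradicts Lemma \ref{L53}, and proves Theorems \ref{T2} and \ref{T1}. \qed

\subsection{Proof of Corollary \ref{C1}}

In (1) we have $g:=\dim A\ge2$. Let $i:Y\hookrightarrow A$ be a smooth surface cut out by $g-2$ hyperplanes. The Lefschetz isomorphism $i_*i^*:H^2(A)\to H^{2g-2}(A)$ has an inverse induced by a class in $\CH^2(A\times A)_\Q$ \cite[Appendix to \S2]{Kl}. Its restriction $\Gamma$ to $A\times Y$ satisfies $\Gamma^*i^*=\mathrm{id}$ on $H^2(A)$. So $\Gamma^*$ maps $H^2_{\tr}(Y)$ onto $H^2_{\tr}(A)\ne0$, and Theorem \ref{T2} applies.

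In (2), $X$ carries an ample divisor whose components are rational curves, by the theorem of Bogomolov and Mumford (see \cite{LL} for arbitrary characteristic). This divisor is connected and meets every curve. So, as in \cite{BV}, all points on rational curves have the same class in $\CH_0(X)$. The points of any dense open subset generate $\CH_0(X)$. By Theorem \ref{T1}, they cannot all have that class. \qed

\section{Fields of transcendence degree at most one}\label{S6}

Here we record why the hypothesis on $k$ cannot be weakened. The following is a known consequence of Soul\'e's theorem \cite{So} that a homologically trivial one-cycle on a product of curves over a finite field is torsion.

\begin{prop}\label{P61}
Let $E$ and $E'$ be ordinary elliptic curves over $\ol\F_p$, and let $k$ be algebraically closed of transcendence degree at most $1$ over $\F_p$. Then $X=(E\times E')_k$ has $\rho(X)\le4<6=b_2(X)$, but $T(X)_\Q=0$.
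\end{prop}

\begin{proof}
We have $\rho(X)=2+\operatorname{rank}\Hom(E,E')\le4$. For the vanishing we may assume that $k=\ol{\F_p(t)}$. A class in $T(X)_\Q$ is then the generic fiber of a one-cycle on $E\times E'\times C$, where $C$ is a smooth projective pointed curve and everything is defined over a finite field. The projector onto $h^1(E)\otimes h^1(E')$ is the identity on $T(X)$. So we may take the cycle in
\[
\bigoplus_{i=0}^2\CH^2\big(h^1(E)\otimes h^1(E')\otimes h^i(C)\big)_\Q.
\]
The components with $i=0,1$ are homologically trivial, hence zero by Soul\'e's theorem. The component with $i=2$ is supported over a point of $C$.
\end{proof}

Together with Theorem \ref{T1}, this determines the algebraically closed fields of characteristic $p$ over which $\rho<b_2$ forces a nonzero Albanese kernel on surfaces. They are exactly those of transcendence degree at least two.

In higher dimension, the proof of Corollary \ref{C1}(1) applies to any variety for which the inverse of the Lefschetz isomorphism on $H^2$ is algebraic. We have not removed this hypothesis. The obstacle is that the vertical cycles in \eqref{E52} would then be curves in fibers of dimension at least three, and their classes are not known to be accounted for by divisors.

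\end{document}
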